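# The Steklov Spectrum of Generic Convex Polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that almost every convex polyhedron in $\mathbb R^3$ with $N$ vertices is determined by its Steklov spectrum, up to congruence, among all convex polyhedra with at most $N$ vertices. The proof rests on a Poisson relation for the Dirichlet-to-Neumann map of a convex polyhedron, and on a trace formula for the waves that run along an edge and are reflected at its ends.

## 1 Introduction and Main Result

Let $\Omega\subset\mathbb R^3$ be a bounded convex polyhedron. Its *Steklov eigenvalues* $0=\sigma_0<\sigma_1\le\cdots$ are the numbers $\sigma$ for which
$$\Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=\sigma u\ \text{ on }\partial\Omega$$
has a non-zero solution. They are the eigenvalues of the Dirichlet-to-Neumann map $\Lambda$ on $L^2(\partial\Omega)$. The first two Weyl coefficients record the surface area and a single sum over the edges. This article asks whether the spectrum records the individual edges, and the way in which they fit together.

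**Theorem 1.1.** *Let $N\ge4$. For Lebesgue almost every $N$-tuple of points of $\mathbb R^3$ in convex position, the convex hull $\Omega$ has the following property. Every convex polyhedron with at most $N$ vertices and the same Steklov spectrum as $\Omega$ is congruent to $\Omega$.*

*Remark.*

- The second polyhedron is not assumed to be generic, or to have the combinatorial type of $\Omega$.
- If an edge $e$ has length $\ell_e$ and interior dihedral angle $\alpha_e$, then the quantity detected in the spectrum is the *travel time*
$$\tau_e:=\frac{\ell_e}{\sin(\alpha_e/2)}.$$
- The proof uses both the genericity of $\Omega$ and the bound on the number of vertices. Whether either can be removed is left open.

Earlier results for domains with edges mostly concern the Weyl law. Two-term laws were proved for cuboids by Girouard, Lagacé, Polterovich and Savo [5], and for spherical cylinders by Bullent [1]. They determine a cube among cuboids, and a spherical cylinder among spherical cylinders. Ivrii [10] treats smooth edges, obtaining a second term when the edges are re-entrant and a non-periodicity condition holds. Park [15] computes the edge coefficient for every convex angle and proves the two-term law for the regular tetrahedron.

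More is known about the inverse problem in the plane. The spectrum of a generic curvilinear polygon determines its side lengths [12], and there are finiteness and uniqueness results for convex polygons [2]. On the other hand, non-congruent isospectral convex plane domains exist [8]. In $\mathbb R^3$ the ball is determined among smooth domains with connected boundary [16].

No previous uniqueness result appears to cover a set of polyhedra of positive measure, even for $N=4$. A polyhedron with $N$ vertices has up to $3N-6$ parameters, so the Weyl coefficients cannot suffice. The missing invariants are found here in the wave trace, in the spirit of Duistermaat and Guillemin [3]. The use of genericity is modelled on Wolpert's theorem for hyperbolic surfaces [20] and on the unlabelled rigidity theory of Gortler, Theran and Thurston [6].

## 2 Outline of the Proof of Theorem 1.1

The argument has three steps.

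- Show that the wave trace of any convex polyhedron is small, except at times which are algebraic in its vertices (Section 4).
- Show that, for almost every polyhedron, it is large at the $3N-6$ times $2\tau_e$ (Section 5). An isospectral partner is then an algebraic function of $\Omega$.
- Show that an algebraic map preserving the first two Weyl coefficients (Section 6) sends each polyhedron to a congruent one (Section 7).

The *phase space* $Z$ is compressed over the edges and vertices, as in [18]. It consists of:

- pairs $(x,\xi)$, with $x$ in an open face and $\xi$ a unit tangent vector;
- pairs $(x,\zeta)$, with $x$ in an open oriented edge $e$ and $\zeta$ in
$$\mathcal S_e:=[-1,1]\cup\{\pm1/\sin(m\alpha_e/2): m\text{ odd},\ 0<m\alpha_e<\pi\};$$
- the vertices.

For a face point near $e$, let $\zeta$ be the component of $\xi$ along $e$. A neighbourhood of an edge point constrains only $x$ and $\zeta$, and a neighbourhood of a vertex constrains only $x$. Then $Z$ is compact.

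A *trajectory* is a path in $Z$, made of finitely many pieces, obeying these rules.

- In a face it moves with constant velocity $\xi$.
- On meeting an edge transversally it continues into either adjacent face, with the same $\zeta$.
- An edge point with $|\zeta|\ge1$ moves along the edge with velocity $1/\zeta$.
- On reaching a vertex it leaves at once, along any face or edge in one of these ways.

The *Stokes orbit* of $e$ runs back and forth along $e$ with $|\zeta|=1/\sin(\alpha_e/2)$, and has period $2\tau_e$.

By unfolding, the duration of any closed trajectory is a finite sum
$$\sum_{e,\ m\text{ odd}}n_{e,m}\frac{\ell_e}{\sin(m\alpha_e/2)}+\sum_iL_i,\qquad n_{e,m}\in\mathbb N_0. \tag{2.1}$$
Here each $L_i>0$ is half the distance between two vertices in a planar unfolding of a chain of faces. If the trajectory meets no vertex, this is seen by traversing it twice, so that the unfolding is a translation. In particular, (2.1) is algebraic over the field generated by the co-ordinates of the vertices.

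Fix a real $f\in C_c^\infty(\mathbb R)$ with integral $1$, and define the *windowed wave trace*
$$\mathcal T_\lambda(t):=\sum_je^{-it\sigma_j}f\Big(\frac{\sigma_j-\lambda}{\lambda^{29/30}}\Big).$$

**Proposition 2.1** (Proved in Section 4). *Let $t>0$. If there is no closed trajectory of duration $t$, then $\mathcal T_\lambda(t)=O(\lambda^{3/10})$ as $\lambda\to\infty$.*

**Proposition 2.2** (Proved in Section 5). *Let $e$ have endpoints $v,w$. If its Stokes orbit is the only closed trajectory of duration $2\tau_e$, then*
$$\mathcal T_\lambda(2\tau_e)=\frac{\tau_e}{\pi}R_{v,e}R_{w,e}\,\lambda^{29/30}+o(\lambda^{29/30}).$$
*The number $R_{v,e}\in\mathbb C$ depends only on the tangent cone at $v$ and its edge $e$. Among convex cones with a given number of edges, it is real-analytic and does not vanish on any non-empty open set.*

Move a polyhedron so that one vertex is at the origin, a second is on the first axis and a third is in the first co-ordinate plane. Call it *generic* if the remaining $3N-6$ *normalised co-ordinates* are algebraically independent over $\mathbb Q$. Almost every polyhedron is generic. A generic polyhedron has triangular faces, and so has $3N-6$ edges.

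**Proposition 2.3** (Proved in Appendix A). *For a generic polyhedron the numbers $\tau_e$ are algebraically independent over $\mathbb Q$, and the Stokes orbit of each edge $e$ is the only closed trajectory of duration $2\tau_e$.*

Next, define
$$J(\alpha):=\int_0^\infty\big(\tanh(\pi\nu)\coth(\alpha\nu)-1\big)\,d\nu,\qquad \mathcal E(\Omega):=\sum_e\ell_eJ(\alpha_e).$$
The function $J/\pi$ is Park's edge coefficient [15]. Its value $1/(2\pi)$ at a right angle agrees with [1, 5].

**Proposition 2.4** (Proved in Section 6). *The Steklov spectrum of a convex polyhedron determines $|\partial\Omega|$ and $\mathcal E(\Omega)$.*

**Proposition 2.5** (Proved in Section 7). *Let $\Phi$ be an analytic diffeomorphism, with algebraic components, between two connected open sets of convex polyhedra with $N$ vertices and triangular faces, in normalised co-ordinates. If $\Phi$ preserves $|\partial\Omega|$ and $\mathcal E(\Omega)$, then $\Phi(\Omega)$ is congruent to $\Omega$.*

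### 2.1 Further Notation and Definitions

- $h:=1/\lambda$, $\ \delta:=h^{1/10}$ and $\omega:=h^{1/30}$. Families may be indexed by any sequence $h\to0$.
- *Negligible* means $O(h^n)$ in norm for every $n$, and $\equiv$ denotes equality up to a negligible error.
- $X$ denotes $\Omega$ or one of its tangent cones (a half-space, a wedge or a vertex cone), and $\Sigma:=\partial X$.
- On a wedge, $y$ is the co-ordinate along the edge, $D_y:=-i\partial_y$, and $r$ is the distance to the edge. On a vertex cone, $r$ is the distance to the vertex.
- A family $u$ is *localised in $Y\in I$*, for a self-adjoint operator $Y$, if $\mathbb 1_I(Y)u\equiv u$.
- $\operatorname{ad}_Y^jT$ denotes the $j$-fold commutator of $T$ with $Y$.

## 3 Collected Properties of Dirichlet-to-Neumann Maps

### 3.1 Properties of Poisson Operators

Let $P_\kappa:L^2(\Sigma)\to L^2(X)$ and $\Lambda_\kappa$ be the Poisson operator and the Dirichlet-to-Neumann map of $-\Delta+\kappa^2$. Here $X$ may also be a convex plane sector. By convexity, the kernel of $P_\kappa$ is bounded by that of a supporting half-space. Schur's test and differentiation of the energy give
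$$\|P_\kappa\|^2\le\kappa^{-1},\qquad \partial_\kappa\Lambda_\kappa=2\kappa P_\kappa^*P_\kappa. \tag{3.1}$$

The Dirichlet problem in a convex domain is $H^2$-regular [7, Chapter 3]. Hence $P_1^*=-\partial_\nu(1-\Delta_{\rm Dir})^{-1}$ maps $L^2(X)$ into $H^{1/4}(\Sigma)$. By interpolation this space is the domain of $\Lambda^{1/4}$. On a cone, scaling therefore gives
$$\|P_\kappa(1+\Lambda/\kappa)^{1/4}\|^2\le C\kappa^{-1}. \tag{3.2}$$

### 3.2 Properties of the Sector

Let $\mathsf D$ denote $\Lambda_1$ on the sector of angle $\alpha\in(0,\pi)$. After Fourier transformation in $y$, the fibre of $\Lambda$ on the wedge at frequency $k\ne0$ is unitarily equivalent to $|k|\mathsf D$.

The spectrum of $\mathsf D$ below $1$ consists of the simple eigenvalues $\sin(m\alpha/2)$, with $m$ odd and $0<m\alpha<\pi$. These are Ursell's edge waves [17], and their completeness is due to Komech, Merzon and Zhevandrov [11]. See [14, §2.1] for the equivalent statement about the Robin Laplacian.

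**Lemma 3.1.** *On the sector, $2P_1^*P_1-\mathsf D^{-1}$ is compact, and $\mathsf D$ has no eigenvalue in $[1,\infty)$.*

*Proof.* Both $P_1^*P_1$ and $\mathsf D^{-1}$ gain regularity, so they become compact on multiplication by a compactly supported function. For data on one ray at distance at least $\rho$ from the vertex, the Dirichlet and Neumann solutions differ from the half-plane solutions by $O(e^{-c\rho})$. In the half-plane both $2P_1^*P_1$ and $\mathsf D^{-1}$ equal $(1-\partial^2)^{-1/2}$. This proves compactness.

The second claim uses the classical functional equation for a wedge. Suppose that $\mathsf Du=\sigma u$ with $\sigma\ge1$, where $u\ne0$ is even or odd. Let
$$F(z):=\int_0^\infty u(r)e^{-r\cos z}\,dr,\qquad|\operatorname{Re}z|<\pi/2,$$
the integral being over one ray. Then $F$ is even, $F\neq0$, and $|F(z)|\le C(\operatorname{Re}\cos z)^{-1/2}$. Green's formula with the plane waves $e^{-r\cos(\varphi-z)}$, in polar co-ordinates $(r,\varphi)$, gives
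$$(\sigma-\sin(z+\alpha))F(z+\alpha)=\pm(\sigma+\sin z)F(z). \tag{3.3}$$
This continues $F$ meromorphically across $\operatorname{Re}z=\pi/2$, and the bound excludes poles on that line. The function $\sigma-\sin z$ has two zeros there, counted with multiplicity, while $\sigma\pm\sin z$ has none in $|\operatorname{Re}z|<\pi/2$. Applying (3.3) repeatedly, $F$ has at least two zeros on the cylinder obtained by gluing the sides of the strip $|\operatorname{Re}z|\le\alpha/2$.

Put $p(t):=\sigma-\sin(\alpha/2+it)$. By (3.3), the values of $F$ on the two sides differ by the factor $\pm\bar p/p$. Hence $\log|F|$ is well defined on the cylinder, and its normal derivative jumps by $2(\arg p)'$ across the seam. So
$$M(t):=\int_{-\alpha/2}^{\alpha/2}\log|F(x+it)|\,dx$$
has, as its second derivative, $2(\arg p)'$ plus a mass $2\pi$ for each zero. The total increment of $\arg p$ is $-(\pi+\alpha)$. Therefore $M'(t)-M'(-t)$ is eventually positive. This contradicts $M(t)+M(-t)\to-\infty$. ∎

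### 3.3 Properties of the Screened Operator

The non-local part of $\Lambda$ is removed by a potential supported away from the boundary. A related artificial mass is used in [4]. Let $\vartheta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
$$V(x):=\delta^{-2}\prod_{\text{faces}}\vartheta\big(\delta^{-1}\operatorname{dist}(x,\text{plane of the face})\big),\qquad q(u):=\int_X|\nabla u|^2+V|u|^2 .$$
Integration along segments of length $O(\delta)$ gives
$$\|u\|_{L^2(X)}^2\le C\delta^2q(u). \tag{3.4}$$

Let $L$ and $P_V$ be the Dirichlet-to-Neumann map and Poisson operator of $-\Delta+V$. Put
$$H:=hL,\qquad U(t):=e^{-itL}.$$
Take $\kappa=1/\delta$. From (3.1), (3.4) and $P_V=P_\kappa+(V-\Delta_{\rm Dir})^{-1}(\kappa^2-V)P_\kappa$,
$$\Lambda\le L\le\Lambda_\kappa\le\Lambda+2/\delta,\qquad\|P_Vu\|\le C\|P_\kappa u\|. \tag{3.5}$$
The same holds for the fibre $L_k$ on a wedge, with $\Lambda_{|k|}$ in place of $\Lambda$ and $\kappa^2=k^2+\delta^{-2}$.

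A *wave* is a bounded family $u$ in $L^2(\Sigma)$ with $u=\mathbb 1_{|H-1|\le C\omega}\,u$ for some $C$.

**Lemma 3.2.**

*(a) On $\Omega$, $\ \mathcal T_\lambda(t)=\operatorname{Tr}U(t)f((H-1)/\omega)+O(\delta^{-3})$.*

*(b) On a cone, $U(t)u=e^{-it\Lambda}u+o(1)$ for every wave $u$ and bounded $t$.*

*(c) Let $g$ be supported in a fixed compact subset of $(0,\infty)$, with $g^{(j)}=O(\omega^{-j})$ for all $j$. Then $\chi_1g(H)\chi_2\equiv0$ if $\chi_1,\chi_2$ are bounded functions whose supports are a positive distance apart. If $X$ and $X'$ coincide near the compact support of $\chi$, then $g(H_X)\chi\equiv g(H_{X'})\chi$. On a half-space, $g(H)\equiv g(h|D|)$.*

*Proof.* (a) By minimality of the energy, $0\le L-\Lambda\le P_0^*VP_0$. The Poisson kernel has integral $1$ and is at most $C\operatorname{dist}(x,\Sigma)^{-2}$. Thus
$$\operatorname{Tr}(L-\Lambda)\le C\int V\operatorname{dist}(x,\Sigma)^{-2}\,dx\le C\delta^{-3}.$$
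By Duhamel's formula, $\|e^{isL}-e^{is\Lambda}\|_1\le C|s|\delta^{-3}$. Now integrate against the Fourier transform of $e^{-it\sigma}f((h\sigma-1)/\omega)$.

(b) Let $\Pi:=\mathbb 1_{[1/2,2]}(h\Lambda)$. By (3.5), $u=\Pi u+o(1)$. By (3.1), (3.2) and (3.5),
$$\|(L-\Lambda)\Pi\|^2\le\frac2\delta\|\Pi(L-\Lambda)\Pi\|\le\frac C\delta\int_0^{1/\delta}(h\kappa)^{1/2}d\kappa=O(h^{1/4}).$$
Apply Duhamel's formula.

(c) The operator $M:=(1+H)^{-1}$ is obtained from the form $hq(u)+\|u\|_\Sigma^2$. By (3.4), this form remains coercive after conjugation by $e^{c\phi/\delta}$, for small $c$ and bounded $\phi$ with $|\nabla\phi|\le1$. Hence the conjugate of $M$ has norm at most $1$, and that of $e^{isM}$ has norm at most $e^{|s|}$. The weighted estimate also bounds the solution inside $X$. Cutting this solution off shows that $(M_X-M_{X'})\chi=O(e^{-c'/\delta})$.

The first two claims therefore hold for $e^{isM}$, uniformly in $|s|\le h^{-1/20}$. Up to a negligible error, $g(H)$ is a Fourier integral of these operators. On a half-space $L$ is a Fourier multiplier, which equals $|\xi|+O(\delta^{-1}e^{-\delta|\xi|})$. ∎

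## 4 Propagation Over Faces, Edges and Vertices

### 4.1 Wave Front Sets

Write $G:=g((H-1)/\omega)$, where $g\in C_c^\infty(\mathbb R)$ is real and equals $1$ on an interval large enough for the waves at hand. On waves, $U(t)=e^{-itK}$, where
$$K:=Lg_1(H)$$
and $g_1\in C_c^\infty(0,\infty)$ is a fixed real function equal to $1$ on $[1/2,2]$. On an unbounded $X$, initial waves are always taken to be negligible outside a compact set.

A *cutoff* at a face point, an edge point or a vertex is, respectively, an operator
$$Q=\tilde\chi\,b(hD)\,\chi,\qquad Q=\tilde\chi\,b(hD_y)\,\chi,\qquad Q=\chi .$$
Here $b\in C_c^\infty$, and $\chi,\tilde\chi\in C_c^\infty(\mathbb R^3)$ are supported near the point, with $\tilde\chi=1$ near $\operatorname{supp}\chi$. The symbol, $\chi b$ or $\chi$, is a function on $Z$. A point $z$ lies outside $\operatorname{WF}(u)$ if $Qu\equiv0$ for some cutoff with symbol $1$ near $z$.

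By Lemma 3.2(c), and up to negligible errors, $G$ is local in space, is a Fourier multiplier on the faces, and commutes with $hD_y$ near an edge. By (3.5) and Section 3.2, on a wedge $b(hD_y)G=0$ for small $h$ whenever $b$ vanishes near $\mathcal S_e$. The ordinary semiclassical calculus, on the faces and in the variable $y$, now gives the following facts.

- For any bounded family $w$, both $GQw$ and $GQ^*w$ are waves with wave front set in the support of the symbol.
- If $u$ is a wave and the symbol is supported away from $\operatorname{WF}(u)$, then $Qu\equiv0$.
- Over a compact region, every open cover of $Z$ has finitely many subordinate cutoffs with $\sum Q_iu\equiv u$ for all waves $u$.

Write $z\to_tz'$ unless there are neighbourhoods $O,O',I$ of $z,z',t$ such that $\langle U(t_h)u,u'\rangle\equiv0$ for all waves with $\operatorname{WF}(u)\subset O$ and $\operatorname{WF}(u')\subset O'$, and all $t_h\in I$. This relation is closed. Complex conjugation shows that it is invariant under time reversal. On $\Omega$, inserting a fine partition $\sum GQ_i$ at time $s$ gives
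$$z\to_{s+t}z''\ \Longrightarrow\ z\to_sz'\to_tz''\ \text{ for some }z'. \tag{4.1}$$

The following *transfer principle* will be used repeatedly. Suppose that $X$ and $X'$ coincide near $\operatorname{supp}\chi$, that $u\equiv\chi u$, and that $U_{X'}(t)u$ is negligible near $\operatorname{supp}\nabla\chi$ during a bounded time interval containing $0$. Then $U_X(t)G_X\chi u\equiv\chi U_{X'}(t)u$ during that interval. Indeed, by Lemma 3.2(c), the right-hand side solves $i\partial_t w\equiv K_Xw$.

### 4.2 Position and Dilation

Suppose that $\operatorname{ad}_Y^jT=O(\varepsilon^j)$ for all $j\ge0$. Then $[T,\phi(Y)]$ has the usual Taylor expansion in iterated commutators. In particular $\mathbb 1_I(Y)T\mathbb 1_{I'}(Y)=O((\varepsilon/a)^\infty)$ for intervals $I,I'$ a distance $a$ apart.

The next lemma is a version of the velocity estimates of Hunziker, Sigal and Soffer [9]. Dilations are used near an edge in a similar way in [10, 15].

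**Lemma 4.1.** *Let $Y$ be self-adjoint, and let $G_1$ be a self-adjoint contraction commuting with $K$. Suppose that, for all $j\ge1$,*
$$\operatorname{ad}_Y^jK=O(\delta^{j-1}),\qquad\operatorname{ad}_Y^jG_1=O(\delta^j),\qquad\|G_1(i[K,Y]-c)G_1\|\le\eta .$$
*Let $u\equiv G_1u$ be a bounded family localised in $Y\in[a,b]$. Then, for bounded $t\ge0$, $e^{-itK}u$ is localised in every neighbourhood of $[a+(c-\eta)t,\ b+(c+\eta)t]$.*

*Proof.* Let $\phi\in C_c^\infty(b,\infty)$ be real, and let $\Psi$ be the primitive of $\phi^2$ vanishing at $b$. Choose $\tilde\phi\in C_c^\infty(b,\infty)$ equal to $1$ near $\operatorname{supp}\phi$. Evaluate these functions at $Y-(c+\eta)t$. The commutator expansion gives
$$i[K,\Psi]\equiv\phi\,i[K,Y]\,\phi+\tilde\phi\,O(\delta)\,\tilde\phi,\qquad \phi u_t\equiv G_1\phi u_t+O(\delta)\tilde\phi u_t,$$
where $u_t=e^{-itK}u$. Hence
$$\frac d{dt}\langle\Psi u_t,u_t\rangle\le C\delta\|\tilde\phi u_t\|^2+O(h^\infty).$$
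Now $\tilde\phi^2$ is dominated by another function of the same form as $\Psi$, and all such functions have negligible expectation at $t=0$. Iteration gains any power of $\delta$. The lower bound is symmetric. ∎

Let $A$ generate the unitary dilations in $r$ on $L^2(\Sigma)$, for a wedge or a vertex cone, and put $B:=hA$. Define $B_\rho$ in the same way, with the vector field $r\partial_r$ cut off smoothly between $r=4\rho$ and $r=8\rho$.

Conjugation by either group changes $q$ smoothly. All derivatives with respect to the group parameter are bounded by multiples of $q$, by (3.4). Hence $(1+H)^{-1}$ varies smoothly, uniformly in $h$, and for fixed $g\in C_c^\infty(0,\infty)$,
$$\operatorname{ad}_B^jg(H)=O(h^j),\qquad\operatorname{ad}_{B_\rho}^jg(H)=O(h^j). \tag{4.2}$$

**Lemma 4.2.** *There is a constant $C_0$ such that, for every fixed $\rho>0$, a wave which is negligible outside $r\le\rho$ is localised in $|B|\le C_0\rho$.*

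*Proof.* One has $\|B_\rho u\|^2\le Ch^2(\rho^2\|\nabla_\Sigma u\|^2+\|u\|^2)$. Operator monotonicity of the square root and the trace theorem give $|B_\rho|\le C(\rho H+h)$. Hence $\|\mathbb 1_{|B_\rho|>a}\,g_1(H)\|\le1/2$ for $a\ge C_1\rho$ and small $h$. Since $u=g_1(H)u$, (4.2) gives
$$\|\mathbb 1_{|B_\rho|>a}u\|\le\tfrac12\|\mathbb 1_{|B_\rho|>a-\sqrt h}\,u\|+O(h^\infty).$$
Iterating $\rho h^{-1/2}$ times shows that $u$ is localised in $|B_\rho|\le(C_1+1)\rho$. Finally, $e^{isB}u\equiv e^{isB_\rho}u$ for $|s|\le1/(2h)$. So $\phi(B)u\equiv\phi(B_\rho)u$ for every $\phi\in C_c^\infty(\mathbb R)$. ∎

On a wedge, put $\beta:=r\xi_r$ at face points and $\beta:=0$ at edge points. Define
$$c(\zeta):=\zeta\ \text{ for }|\zeta|\le1,\qquad c(\zeta):=1/\zeta\ \text{ for }|\zeta|\ge1 .$$

**Lemma 4.3.** *Let $t\ge0$. On a wedge, $z\to_tz'$ implies*
$$\zeta'=\zeta,\qquad y'=y+tc(\zeta),\qquad\beta'=\beta+t(1-\zeta c(\zeta)). \tag{4.3}$$
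*On a cone with vertex $v$, $\ v\to_tv$ implies $t=0$.*

*Proof.* A wave with wave front set close to $z$ is localised near $\zeta$, $y$ and $\beta$ for the operators $hD_y$, $y$ and $B$. For $B$ at an edge point or a vertex this is Lemma 4.2, and otherwise it is the ordinary calculus. On a wedge $hD_y$ is conserved. It remains to apply Lemma 4.1 to $y$ and $B$. Take $G_1=g(H)b(hD_y)$, where $g,b$ are fixed, with small supports around $1$ and $\zeta$.

In the fibres, $i[L,y]=\partial_kL_k=2kP_V^*P_V$, which is bounded by (3.1) and (3.5). Moreover,
$$\partial_kP_V=-2k(V+k^2-\Delta_{\rm Dir})^{-1}P_V,$$
so each further derivative gains a factor $\delta$. This gives the commutator bounds for $y$, and (4.2) gives those for $B$.

Next consider $G_1\partial_kL_kG_1$, letting first $h\to0$ and then the supports of $g,b$ shrink. If $\zeta\ne0$, then $|k|\asymp1/h$ and $V$ may be dropped with error $o(1)$. One obtains $\operatorname{sgn}(\zeta)\,2P_1^*P_1$, compressed to a small spectral interval of $\mathsf D$ around $1/|\zeta|$.

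- If $0<|\zeta|\le1$, this is $\zeta+o(1)$ in norm, by Lemma 3.1.
- If $|\zeta|>1$, the interval contains a single simple eigenvalue. Differentiating the corresponding eigenvalue $\kappa/|\zeta|$ of $\Lambda_\kappa$ gives $1/\zeta$.
- If $\zeta=0$, then (3.5) bounds the norm by $C\|P_1g(h\kappa\mathsf D)\|^2+o(1)$, with $h\kappa$ small. This tends to $0$ by (3.2).

Thus the velocity of $y$ is $c(\zeta)$.

Dilation by $e^s$ transforms $L_k$ into $e^s$ times the operator with frequency $e^{-s}k$ and potential $e^{-2s}V(e^{-s}\cdot)$. The change of potential contributes $O(\delta^{-2}\|P_V\|^2)=O(1/\delta)$ to the derivative in $s$. Hence
$$i[L,B]=H-hk\,\partial_kL_k+O(h/\delta),$$
and the velocity of $B$ is $1-\zeta c(\zeta)$. On a vertex cone the same calculation gives $i[L,B]=H+O(h/\delta)$, and so, with $G_1=g(H)$, the velocity is $1$. ∎

### 4.3 The Poisson Relation

**Proposition 4.4.** *On $\Omega$, if $z\to_tz'$ with $t\ge0$, then a trajectory of duration $t$ joins $z$ to $z'$.*

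*Proof.* Suppose that the line from $z$ stays in an open face for time $t$. On any $X$, the claim then follows by transfer from $e^{-it|D|}$. The same applies to the backward line from $z'$.

On a wedge, (4.3) covers the remaining cases. If $|\zeta|\ge1$, both points are on the edge and the claim is immediate. If $|\zeta|<1$, the line from $z$ reaches the edge after time $-\beta/(1-\zeta^2)$, and the backward line from $z'$ after time $\beta'/(1-\zeta^2)$. By (4.3) these times add up to $t$, and the two lines reach the same point.

For small $c>0$, each point $z$ of $\partial\Omega$ other than a vertex has a ball of radius $4c\operatorname{dist}(z,\text{vertices})$ in which $\Omega$ agrees with a wedge or a half-space. All speeds are at most $1$, so transfer proves the claim for $t\le c\operatorname{dist}(z,\text{vertices})$.

Now apply (4.1) repeatedly with steps of this size. Either the process terminates, or the points converge to a vertex $v$ at some time $s\le t$. In the second case the trajectory reaches $v$ with finitely many pieces, since near $v$ it unfolds to a straight line tending to $v$. By closedness, $v\to_{t-s}z'$. The same argument applies backwards from $z'$.

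It therefore suffices to find $t_0>0$ such that, for vertices $v,v'$ and $0\le s\le t_0$, the relation $v\to_sv'$ forces $s=0$ and $v=v'$. This gives the claim for $t\le t_0$, and (4.1) then gives it for all $t$.

Fix a small spherical shell around $v$, and take $t_0$ much smaller than its radius. Apply the short-time statement backwards from the points of the shell. It shows that waves starting within $t_0$ of $v$ stay negligible on the shell for time $t_0$. By transfer, such waves evolve as on the tangent cone at $v$. Lemma 4.3 completes the proof. ∎

*Proof of Proposition 2.1.* Put $F:=f((H-1)/\omega)$, which has rank $O(h^{-2})$. Take a partition $\sum Q_i$, and slightly larger cutoffs with $\tilde Q_iQ_i\equiv Q_i$. Then
$$\operatorname{Tr}U(t)F\equiv\sum_i\operatorname{Tr}Q_iU(t)F\tilde Q_i. \tag{4.4}$$
By Proposition 4.4, no point satisfies $z\to_tz$. So every term is negligible if the partition is fine enough. Apply Lemma 3.2(a). ∎

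## 5 Trace Formula Over Edge Localised Waves

Fix an edge $e$. Write $\alpha=\alpha_e$ and $s=\sin(\alpha/2)$, and let $x_1$ be the co-ordinate along the bisector of the normal sector. For $k>0$ the Stokes waves $e^{-k(x_1\mp iy)}$ are harmonic, and satisfy $\partial_\nu u=sku$ on the wedge. Define the *Stokes packets*
$$S_\pm a:=\int_0^\infty a(k)\,n_k\,e^{-k(x_1\mp iy)}\,dk,\qquad n_k:=\Big(\frac{k\cos(\alpha/2)}{2\pi}\Big)^{1/2}.$$
Their boundary values have norm $\|a\|_{L^2}$.

For $hk$ near $1/s$, the function $Ve^{-kx_1}$ is negligible, and $sk$ is a simple eigenvalue separated from the rest of the fibre spectrum by a gap of order $1/h$. Hence a wave with wave front set near a point of $e$ with $\zeta=\pm1/s$ is, up to a negligible error, a packet $S_\pm a$. Its amplitude $a$ can be taken to be a fixed cutoff in $hk$ times the Fourier transform of a function supported near that point. Away from the vertices it evolves by $a\mapsto e^{-iskt}a$.

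**Lemma 5.1.** *Let $X$ be the tangent cone at an endpoint $v$, with $e$ along $y>0$. There is a number $R=R_{v,e}$, with the properties stated in Proposition 2.2, such that*
$$\langle U(t)S_-a,S_+b\rangle=R\,\langle e^{-iskt}a,b\rangle+o(1)$$
*for bounded $t$ and for all such packets located in $y>0$.*

*Proof.* The first task is to define $R$, which is done by complex scaling. Let $\chi$ be homogeneous of degree $0$, Lipschitz on the unit sphere, equal to $1$ near $e$, and supported in a narrow cone about $e$. Put $\varphi_k:=e^{-k(x_1+iy)}$, $\ \psi_k:=\chi\varphi_k$, and
$$\Theta_k(w):=\int_X\nabla\chi\cdot(\varphi_k\nabla w-w\nabla\varphi_k)\,dx .$$
For compactly supported $w$ this equals $\int_X\nabla\psi_k\cdot\nabla w-sk\int_\Sigma\psi_kw$. On $\operatorname{supp}\nabla\chi$ one has $x_1\ge c|x|$. So, by Hardy's inequality, $\Theta_k$ is a bounded functional on $\dot H^1(X)$, holomorphic in a sector $|\arg k|<\theta_0$.

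For $\operatorname{Im}\sigma>0$, let $\mathcal G(\sigma)\Theta$ be the Lax–Milgram solution $u\in\dot H^1(X)$, with trace in $L^2$, of
$$\int_X\nabla u\cdot\nabla w-\sigma\int_\Sigma uw=\Theta(w).$$
The function
$$m(k,\sigma):=k\,\Theta_k\big(\psi_k-\mathcal G(\sigma)\Theta_k\big)$$
is holomorphic, and is invariant under positive scaling of $(k,\sigma)$. It is therefore a holomorphic function of $\sigma/k$, on a sector containing the positive axis. Define
$$R:=-i\cot(\alpha/2)\,m(k,sk),\qquad0<\arg k<\theta_0 . \tag{5.1}$$
For real $k>0$, the same number is the limit of $-i\cot(\alpha/2)\,m(k,sk+i\eta)$ as $\eta\downarrow0$.

Next, $R$ is identified by Cook's method. For $a\in C_c^\infty(0,\infty)$ put
$$E_a(t):=\chi S_-(e^{-iskt}a),\qquad\Theta_a(t):=\int a\,n_ke^{-iskt}\Theta_k\,dk .$$
On the boundary, $(\Lambda-i\partial_t)E_a=P_0^*\Theta_a$, which is a Schwartz function of $t$ with values in $H^{-1/2}(\Sigma)$. Hence $Wa:=\lim_{t\to-\infty}e^{it\Lambda}E_a(t)$ exists in $H^{-1/2}$. It also exists in $L^2$, since $E_a(t)$ is bounded in $H^{1/2}$, and it does not depend on $\chi$. By Duhamel's formula, the harmonic extension of $e^{-it\Lambda}Wa$ is
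$$u_a(t)=\lim_{\eta\downarrow0}\int a\,n_ke^{-iskt}\big(\psi_k-\mathcal G(sk+i\eta)\Theta_k\big)\,dk .$$

The bilinear pairing $\int_\Sigma u_a(t)E_b(-t)$ tends to $0$ as $t\to-\infty$, and to $\int_\Sigma Wa\,Wb$ as $t\to+\infty$. Its derivative is $-i\,\Theta_b(-t)(u_a(t))$. Integrating in $t$ gives
$$\int_\Sigma Wa\,Wb=R\int_0^\infty ab\,dk. \tag{5.2}$$

For an $h$-dependent packet located in $y>0$, the source $\Theta_a(t)$ is negligible and rapidly decreasing on $t\le0$. Thus $S_-a\equiv Wa$, and likewise $\overline{S_+b}\equiv W\bar b$. Since $e^{-it\Lambda}Wa=W(e^{-iskt}a)$, the stated formula follows from (5.2) and Lemma 3.2(b).

Finally, consider the dependence on the cone. Nearby cones are images of $X$ under piecewise linear maps that depend analytically on the edges. Pull (5.1) back to $X$, keeping $k$ and the pulled-back $\chi$ fixed. The form has analytic bounded coefficients and remains invertible, and the functionals are analytic. Hence $R$ is real-analytic. This remains true near cones in which some dihedral angles other than $\alpha$ equal $\pi$.

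Up to reflection, the convex cones with a given number of edges form a connected set. Its closure contains the octant, with the extra edges placed in the face opposite $e$. On the octant,
$$e^{-kx_1}\Big(e^{-iky}+\frac{i-s}{i+s}\,e^{iky}\Big)$$
is an exact solution, so (5.2) gives $R=(i-s)/(i+s)\ne0$. Hence $R$ does not vanish on any non-empty open set. ∎

*Proof of Proposition 2.2.* Let $\gamma$ be the Stokes orbit, let $T=2\tau_e$, and put $R_*=R_{v,e}R_{w,e}$. In (4.4) only the cutoffs meeting $\gamma$ contribute.

Let $Q$ be a cutoff at a point of $\gamma$ inside $e$, supported over an interval of length $\varepsilon$. By Lemma 3.2(c) its traces may be calculated on the wedge, where each fibre contributes the single eigenvalue $s|k|$. This gives
$$\operatorname{Tr}QF=\frac{\omega}{2\pi sh}\int_e\chi\,dy+o(\omega/h),\qquad\|QG\|_{HS}^2+\|GQ\|_{HS}^2\le C\varepsilon\,\omega/h . \tag{5.3}$$

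First let $z=\gamma(0)$ lie inside $e$. Divide $[0,T]$ at times $t_j$ with $\gamma(t_j)$ inside $e$, so that each step takes place in a wedge or in a vertex cone. Choose successively small cutoffs $Q^j$ with symbol $1$ near $\gamma(t_j)$. Then take any wave $u$ with wave front set sufficiently close to $z$, and put $u_j:=GQ^jU(t_j)u$.

A trajectory from $z$ to $\gamma(t_{j+1})$ of duration $t_{j+1}$ must follow $\gamma$, since it extends to a closed trajectory of duration $T$. So, by Proposition 4.4,
$$u_{j+1}\equiv GQ^{j+1}U(t_{j+1}-t_j)u_j .$$
Each $u_j$ is a Stokes packet. By Lemma 5.1, the two reflections multiply its amplitude by $R_{v,e}$ and $R_{w,e}e^{2ik\ell_e}$, up to $o(1)$. The free evolution contributes $e^{-iskT}=e^{-2ik\ell_e}$. Hence $\|Q'(U(T)-R_*)GQ'\|=o(1)$ for every sufficiently small cutoff $Q'$ at $z$.

For cutoffs $Q,\tilde Q$ supported where the symbol of $Q'$ is $1$, place this operator between the Hilbert–Schmidt factors $QG$ and $F\tilde Q$. By (5.3),
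$$\operatorname{Tr}QU(T)F\tilde Q=R_*\operatorname{Tr}QF+o(\omega/h).$$

Now let $\gamma(0)$ be a vertex. Take a cutoff $Q'$ of length $\varepsilon$ with symbol $1$ near $\gamma(T/4)$. For sufficiently small cutoffs $Q,\tilde Q$ at the vertex, uniqueness of $\gamma$ gives
$$QU(T)F\tilde Q\equiv QU(3T/4)\,GQ'F\,U(T/4)\tilde Q .$$
By (5.3), the trace is $O(\varepsilon\omega/h)$.

Sum over the partition and let $\varepsilon\to0$. The two directions along $e$ together give $R_*\cdot2\ell_e\omega/(2\pi sh)=R_*\tau_e\omega/(\pi h)$. Lemma 3.2(a) completes the proof. ∎

## 6 The Edge Term

For the regular tetrahedron, the following expansion is a consequence of [15]. The argument below covers every convex polyhedron.

*Proof of Proposition 2.4.* It will be shown that, as $\mu\to\infty$,
$$\sum_j\frac2{(\sigma_j+\mu)^3}=\frac{|\partial\Omega|}{2\pi\mu}+\frac{\mathcal E(\Omega)}{\pi\mu^2}+o(\mu^{-2}). \tag{6.1}$$
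Let $p_t^X$ be the kernel of $e^{-t\Lambda}$ on $X$. It is smooth on the open faces. Its Laplace transform $G_\mu^X$ is the Green function for the boundary condition $\partial_\nu u+\mu u=0$. The Sobolev inequalities give the standard bounds
$$0\le p_t^X\le Ct^{-2},\qquad G^X_\mu(x,x')\le C|x-x'|^{-1},$$
where on $\Omega$ one takes $t\le1$ and $\mu\ge1$.

Suppose that $X$ and $X'$ agree in the ball of radius $\rho$ about a point $x$ of an open face. Both heat kernels dominate the one obtained by imposing a Dirichlet condition on the sphere. If $d(x')$ is the distance to the plane of the face, then
$$w(x'):=\rho^{-2}\big(|x'-x|^2-3d(x')^2+3\rho\,d(x')+11\rho/\mu\big)$$
is harmonic. It is at least $1$ on the sphere, and satisfies $\partial_\nu w+\mu w\ge0$ on the faces inside the ball. By the maximum principle, the Dirichlet condition lowers $G_\mu(x,\cdot)$ by at most $Cw/\rho$. Letting $x'\to x$, Fatou's lemma gives
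$$\int_0^\infty e^{-\mu t}\,|p_t^X-p_t^{X'}|(x,x)\,dt\le\frac C{\mu\rho^2}. \tag{6.2}$$

The left side of (6.1) is the integral over $\partial\Omega$ of
$$k_\mu(x):=\int_0^\infty t^2e^{-\mu t}p_t(x,x)\,dt .$$
For a half-space, $p_t(x,x)=1/(2\pi t^2)$ and $k_\mu=1/(2\pi\mu)$. By (6.2), $|\mu k_\mu-1/(2\pi)|\le C\min(1,(\mu r)^{-2})$ at distance $r$ from the edges. Again by (6.2), near an interior point of an edge, $\mu k_\mu$ may be replaced by its value on the wedge, with error $o(1)$.

Put $\Delta_t:=p_t(x,x)-1/(2\pi t^2)$ at distance $1$ from the edge of the wedge. By dominated convergence and scaling, the coefficient of $\mu^{-2}$ per unit length of the edge is
$$2\int_0^\infty\!\!\int_0^\infty t^2e^{-t}r^{-2}\Delta_{t/r}\,dt\,dr=2\int_0^\infty\Delta_t\,dt .$$
Let $D_\mu$ be the difference of the wedge and half-space Green functions on the diagonal at this point. The barrier gives $D_\mu=O(1/\mu)$. By dominated convergence,
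$$D_0-2D_\mu+D_{2\mu}=\int_0^\infty(1-e^{-\mu t})^2\Delta_t\,dt .$$
Letting $\mu\to\infty$ gives $\int\Delta_t\,dt=D_0$.

The wedge is conformal to $\mathbb H^2\times(0,\alpha)$. Take two points on one face, at distance $1$ from the edge and hyperbolic distance $\varrho$ from each other. Separation of variables gives the Neumann Green function as
$$\frac1{2\pi}\int_0^\infty\tanh(\pi\nu)\coth(\alpha\nu)\,\mathrm P_{-1/2+i\nu}(\cosh\varrho)\,d\nu,$$
where $\mathrm P$ is the Legendre function. Subtracting the case $\alpha=\pi$ and letting $\varrho\to0$ gives $D_0=J(\alpha)/(2\pi)$. This proves (6.1). ∎

## 7 Reconstruction of the Polyhedron

The last step uses the singularities of $J$ to separate the terms of $\mathcal E$. For $|w|=1$, put $\theta(w):=1/n$ if $w$ is a root of unity of odd order $n$, and $\theta(w):=0$ otherwise.

**Lemma 7.1.** *The function $J$ extends holomorphically to $\mathbb C\setminus(-\infty,0]$. If $a<0$ and $\alpha(\varepsilon)=a+ic\varepsilon+O(\varepsilon^2)$ with $c\in\mathbb R\setminus\{0\}$, then*
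$$\lim_{\varepsilon\downarrow0}\frac{\varepsilon J(\alpha(\varepsilon))}{\log(1/\varepsilon)}=-\frac{2i}c\,\theta(e^{ia}).$$

*Proof.* Write
$$J(\alpha)=\int\tanh(\pi\nu)(\coth(\alpha\nu)-1)\,d\nu-\frac{\log2}\pi .$$
Integration along the ray $\arg\nu=-\frac12\arg\alpha$ gives the extension. For $\operatorname{Im}\alpha>0$, the same integral along $\arg\nu=-\frac12(\arg\alpha+\pi)$ gives $J(-\alpha)$. The only poles between the rays are $\nu=-im/2$, with $m$ odd and positive. Hence
$$J(\alpha)=J(-\alpha)-4i\sum_{m\ge1,\ m\text{ odd}}\frac{e^{im\alpha}}{1-e^{im\alpha}}.$$

Let $c>0$. The term $J(-\alpha)$ stays bounded. The terms with $e^{ima}=1$ contribute $\theta(e^{ia})\log(1/\varepsilon)/(2c\varepsilon)+O(1/\varepsilon)$ to the sum. Each other term is at most
$$Ce^{-c'm\varepsilon}\min\big((m\varepsilon)^{-1},\,|1-e^{ima}|^{-1}\big).$$
The terms with $|1-e^{ima}|\ge\eta$ contribute $O(1/(\eta\varepsilon))$. The remaining indices have density $O(\eta)$, so they contribute $O(\eta)$ to the limit. Let $\eta\to0$. The case $c<0$ follows by conjugation. ∎

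A theorem of Ihara, Serre and Tate [13] is also required: *an irreducible algebraic curve in $(\mathbb C^*)^2$ which contains infinitely many pairs of roots of unity has the form $\{(u^p,\kappa u^q):u\in\mathbb C^*\}$, with $p,q$ coprime integers and $\kappa$ a root of unity.*

*Proof of Proposition 2.5.* Consider the identity $\mathcal E(\Omega)-\mathcal E(\Phi(\Omega))=0$. Combine the terms whose angles are identical functions of $\Omega$, and discard those whose coefficient vanishes identically. Suppose that some terms remain:
$$\sum_ia_iJ(\alpha_i)=0. \tag{7.1}$$
The functions $a_i$ and $w_i:=e^{i\alpha_i}$ are algebraic.

Call two indices *related* if a non-trivial integer combination of their angles is constant. By Lemma A.1, two angles of the same polyhedron are never related. So this is an equivalence relation whose classes have at most two elements.

Restrict to a real line on which the $\alpha_i$ remain non-constant and distinct, the $a_i$ remain non-zero, and no new relations appear. Complexify the line and remove finitely many points. All the functions are then holomorphic on the universal cover.

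Let $\mathcal D$ be the component containing the starting point of the set where no $\alpha_i$ lies in $(-\infty,0]$. Then (7.1) holds on $\mathcal D$. The parameter of the line is an algebraic function of $w_1$, so any path of values of $\alpha_1$ which avoids a discrete set can be lifted. In particular $\alpha_1$ takes negative values, and $\mathcal D$ is not the whole cover.

The excluded set is a locally finite union of analytic arcs. So $\partial\mathcal D$ contains a compact arc $\Gamma$ on which the angles in a non-empty set $I$ are negative with non-zero derivative, and the others avoid $(-\infty,0]$. Approaching $\Gamma$ normally and using Lemma 7.1,
$$\sum_{i\in I}b_i\,\theta(w_i)=0\quad\text{on }\Gamma,\qquad b_i:=a_i/\alpha_i' . \tag{7.2}$$
After shrinking $\Gamma$, the $b_i$ are continuous and nowhere zero.

Fix $i\in I$. By the theorem above, the functions $w_j$ from two different classes are simultaneously roots of unity at only finitely many points of $\Gamma$. Outside a finite set, (7.2) therefore holds for each class separately. Since $\theta(w_i)\ne0$ on a dense set, the class of $i$ contains a second index $j\in I$, and
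$$w_i=u^p,\qquad w_j=\kappa u^q,\qquad b_i\theta(w_i)+b_j\theta(w_j)=0 .$$
Here $u$ runs over an arc of the unit circle, and $p,q$ are coprime and non-zero.

Fix any root of unity $u_0$, and take $u=u_0u_1$ with $u_1$ of large prime order $n$. Such points are dense, and at them
$$\theta(w_i)=\theta(u_0^p)/n,\qquad\theta(w_j)=\theta(\kappa u_0^q)/n .$$
Taking $u_0=1$ shows that $b_i/b_j$ is a constant $-C$. Hence $\theta(\kappa u_0^q)=C\,\theta(u_0^p)$ for every root of unity $u_0$. Comparing maxima gives $C=1$. So $\kappa u_0^q=1$ exactly when $u_0^p=1$, which forces $\kappa=1$ and $|p|=|q|=1$.

Thus $w_j=w_i^{\pm1}$. Both angles lie in $(0,\pi)$ near the starting point, so $\alpha_i=\alpha_j$ identically. This is a contradiction.

Consequently there is a fixed bijection between the edges of $\Omega$ and those of $\Phi(\Omega)$ which preserves angles and lengths. By Lemma A.2 the lengths are independent variables. By Heron's formula, the area is a sum of square roots of square-free polynomials in these variables, one for each triple of edges bounding a face. Different triples give coprime polynomials, whose square roots are linearly independent. Equality of the areas therefore shows that the bijection sends faces to faces.

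It is thus an isomorphism of the dual graphs. These are planar and $3$-connected, so by Whitney's theorem it is a combinatorial equivalence. Corresponding faces are congruent triangles, and Cauchy's rigidity theorem completes the proof. ∎

*Proof of Theorem 1.1.* Work in normalised co-ordinates. Discard the polyhedra which are not generic, and those for which some $R_{v,e}$ vanishes. The second set is null by Proposition 2.2, because the neighbours of a vertex can be moved freely.

Consider the diffeomorphisms $\Phi$ between sets of polyhedra as in Proposition 2.5 which are algebraic over $\mathbb Q$ and are defined on balls of rational centre and radius. There are countably many. For each $\Phi$ which does not preserve both $|\partial\Omega|$ and $\mathcal E$ identically, discard the set where it preserves both. This set is null, by analyticity.

Let $\Omega$ be one of the remaining polyhedra, and let $\Omega'$ be isospectral to it, with $N'\le N$ vertices. By Propositions 2.2 and 2.3, $|\mathcal T_\lambda(2\tau_e)|\asymp\lambda^{29/30}$ for every edge $e$ of $\Omega$. By Proposition 2.1, each $2\tau_e$ is the duration of a closed trajectory of $\Omega'$.

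So, by (2.1), the $3N-6$ algebraically independent numbers $\tau_e$ are algebraic over the field generated by the $3N'-6$ co-ordinates of $\Omega'$. It follows that $N'=N$, that $\Omega'$ is generic, and that the co-ordinates of each polyhedron are algebraic over those of the other.

By the implicit function theorem, $\Omega'=\Phi(\Omega)$ for one of the maps above. By Proposition 2.4 and the choice of $\Omega$, this map preserves $|\partial\Omega|$ and $\mathcal E$ identically. By Proposition 2.5, $\Omega'$ is congruent to $\Omega$. ∎

## Appendix A: Proof of Proposition 2.3

Fix a triangulation of the sphere with $N$ vertices. Let $\mathcal C\subset\mathbb R^{3N}$ be the set of placements of its vertices in which no face is degenerate. Convexity is not required. Collinearity has codimension two, so $\mathcal C$ is connected.

On $\mathcal C$ the functions $\ell_e$, $\ \alpha_e$ (mod $2\pi$) and $\tau_e^{-2}=(1-\cos\alpha_e)/(2\ell_e^2)$ are analytic. So any independence of their differentials which holds at one point holds on a dense open set. The angle $\alpha_e$ depends on the *quadruple* of vertices of the two faces at $e$, and it depends non-trivially on each of the four.

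For the regular tetrahedron with unit edges, a direct calculation gives
$$\frac{\partial\alpha_e}{\partial\ell_g}=\frac{\sqrt2}3\times\begin{cases}1&g=e,\\3&g\text{ opposite to }e,\\-1&\text{otherwise.}\end{cases} \tag{A.1}$$

**Lemma A.1.** *For $e\ne g$, the differentials $d\alpha_e$ and $d\alpha_g$ are independent on a dense open set.*

*Proof.* If the quadruples differ, each has a vertex which is not in the other. If they agree, both angles belong to one tetrahedron, and any two rows of (A.1) are independent. ∎

**Lemma A.2.** *Assign to each edge $e$ either $\ell_e$ or $\tau_e$. These $3N-6$ functions have independent differentials on a dense open set.*

*Proof.* Let $N=4$. By (A.1), at the regular tetrahedron the matrix $3\,\partial\log\tau/\partial\ell$ equals $I-4O+\mathbf 1\mathbf 1^T$, where $O$ exchanges opposite edges. Consider a principal minor containing $p$ opposite pairs and $q$ further edges. It is a non-zero multiple of $1+q-2p/3$, which cannot vanish since $2p+q\le6$.

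For $N>4$ use vertex splitting, as in [19]. Some edge $vv'$ can be contracted to give a smaller triangulation. Let $a,b$ be the common neighbours of $v$ and $v'$, and put $v'=v+\varepsilon u$ with $|u|=1$. The face normals extend analytically to $\varepsilon=0$, and it suffices to prove independence there, for generic values of the other variables.

The edge $vv'$ contributes a non-zero multiple of $d\varepsilon$. The edges $av$ and $av'$ merge into one edge, with length $\ell$, angle $\alpha$ and unit direction $\hat a$. Their angles satisfy $\alpha_1+\alpha_2=\alpha+\pi$, and $\alpha_1$ is an azimuth of $u$ about $\hat a$. In each of the following cases, the two edges give one differential not involving $du$, and one whose $du$-part is that of a function $\phi_a(u)$.

- If both carry $\tau$, then $\phi_a=\alpha_1$. The first differential is $d\alpha-\kappa_a\,d\log\ell$, where $\kappa_a=2\tan(\alpha_1/2)+2\tan(\alpha_2/2)$ is a non-constant function of $\phi_a$.
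- If exactly one carries $\tau$, then $\phi_a=\alpha_1$ and the first differential is $d\ell$.
- If both carry $\ell$, replace one of them by their difference divided by the function assigned to $vv'$. The first differential is $d\ell$. Up to sign, $\phi_a$ is $u\cdot\hat a$, multiplied by $\sin(\alpha_{vv'}/2)$ if $vv'$ carries $\tau$.

The same applies to $b$.

The functions $\phi_a,\phi_b$ are independent. If $\phi_b$ is an azimuth, then $\phi_a$ is non-constant along the half-circles from $\hat b$ to $-\hat b$, and symmetrically. If neither is an azimuth, their ratio is constant along the great circles through the direction of $\hat a\times\hat b$, while $\phi_a$ is not.

It remains to consider the differentials not involving $du$ or $d\varepsilon$. Their determinant, modulo rigid motions, is affine in each of $\kappa_a,\kappa_b$ that occurs. Up to a non-zero factor, its top coefficient is the determinant for the contracted triangulation, with $\ell$ assigned to the two merged edges. This is generically non-zero by induction. Since $\phi_a,\phi_b$ vary independently, so is the whole determinant. ∎

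*Proof of Proposition 2.3.* Algebraic independence follows from Lemma A.2. Suppose next that $2\tau_e$ equals an expression (2.1). By genericity this is an identity near $\Omega$. It continues meromorphically along analytic paths in $\mathcal C$. The $L_i$ stay bounded along such a path, being square roots of non-negative analytic functions.

Suppose that $n_{g,m}\ne0$ for some edge $g$ and some $m\ge3$, and take the largest such $m$ for this edge. Continue to a placement where $\alpha_g=2\pi/m$ (mod $2\pi$) and no other angle lies in $\pi\mathbb Q$. Such placements exist, because every other angle can be varied with $\alpha_g$ fixed, by moving a vertex outside the quadruple of $g$ or by stretching along $g$. Exactly one term has a pole there, which is impossible.

The identity therefore reads
$$\sum_gn_g'\tau_g+\sum_iL_i=0,$$
where $n'_e=n_{e,1}-2$, and $n'_g=n_{g,1}$ for $g\ne e$.

Fix an edge $g_0$. Continue to a placement where $\alpha_{g_0}=0$ (mod $2\pi$), the quadruple of $g_0$ is a generic planar one, and no other quadruple is coplanar. Only edges with this quadruple have poles there. For such an edge $g$,
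$$\tau_g=\pm\frac{4\cos(\alpha_g/2)A_gA_g'}{3\mathcal V},$$
where $A_g,A'_g$ are the areas of the adjacent faces and $\mathcal V$ is the volume of the quadruple. Hence
$$\sum_gn_g'\epsilon_gA_gA_g'=0,\qquad\epsilon_g\in\{0,\pm1\},\quad\epsilon_{g_0}\ne0 .$$

Distinct edges give distinct pairs among the four triangles of the quadruple. The only relation between the four areas is linear, with coefficients $\pm1$. It does not divide any non-zero quadratic form without square terms. Hence $n'_{g_0}=0$.

All the $n'_g$ therefore vanish. Since the $L_i$ are positive at $\Omega$, none of them occurs. So the trajectory consists of two passes along $e$ with $m=1$, and is the Stokes orbit. ∎
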